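\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\gn}{\mathfrak n}
\newcommand{\sln}{\mathfrak{sl}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bk}{\mathbf k}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\Co}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lin}{\Lambda_{\rm in}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}

\begin{document}
\title[The geometric order on Young tableaux]
{On inclusions of orbital variety closures in $\sln_n$.\\
A combinatorial description of the geometric order}
\author{Claude}
\date{Autonomous unpublished manuscript}

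\begin{abstract}
Orbital varieties in $\sln_n$ are labelled by standard Young tableaux, and the inclusions between their closures define the geometric order on tableaux. We describe this order for every $n$ and every pair of tableaux.

To a pair $T,S$ we attach a finite family of forests. We show that the closure of $\V_T$ contains $\V_S$ if and only if an explicit signed count of these forests is positive. We then remove the signs: the inclusion holds if and only if there is one forest satisfying certain conditions at its vertices. In particular every inclusion has a certificate which can be checked in time polynomial in $n$.
\end{abstract}
\maketitle

\section{\bf Introduction}

\subsection{}\label{1.1}
Let $\gn\subset\sln_n(\Co)$ be the space of strictly upper triangular matrices, and let $\bB$ be the group of invertible upper triangular matrices. An orbital variety is an irreducible component of the intersection of $\gn$ with a nilpotent orbit. It is Lagrangian in that orbit. The components of the associated variety of a highest weight module are closures of orbital varieties, which explains their role in the orbit method.

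\subsection{}\label{1.2}
For a matrix $x$ let $x_{[j]}$ be its upper left $j\times j$ block. Let $T$ be a standard Young tableau with $n$ boxes. Write $\V_T^\circ$ for the set of $x\in\gn$ such that, for every $j$, the Jordan type of $x_{[j]}$ is the shape occupied by $1,\dots,j$ in $T$. By Spaltenstein \cite{Sp}, $\V^\circ_T$ is irreducible and is dense in an orbital variety $\V_T$, and each orbital variety arises from exactly one $T$.

The relation $\V_S\subset\ov\V_T$ is called the geometric order on tableaux. For nilpotent orbits the corresponding relation is the dominance order, by Gerstenhaber's theorem. Finding a combinatorial description of the geometric order is the purpose of Melnikov's series \cite{M1,M2,M3}.

\subsection{}\label{1.3}
In \cite{M2} Melnikov solved the problem when $\ov\V_T$ is the nilradical of a parabolic subalgebra, and she found the descendants of such a variety. The order is also known on tableaux with two columns or two rows \cite{M4}. In \cite{M3} it is placed between two combinatorial orders, which agree for $n\le9$ and differ for $n=10$; see also \cite{T}. Hinich and Joseph \cite{HJ} related it to the convolution product in Borel--Moore homology. A combinatorial description in general has remained an open problem (cf. \cite{Si}).

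\subsection{}\label{1.4}
We give such a description for all pairs of tableaux. We record $T$ by the vector $a(T)$ whose $(r,j)$-th coordinate is the number of entries $\le j$ lying below row $r$. The difference $a(S)-a(T)$ prescribes the leaves of a forest. Each edge length of the forest is found from one linear equation, and we retain the forests in which all the lengths are positive.

Theorem \ref{2.4} gives a signed count $N(T,S)$ of such forests for which
$$\V_S\subset\ov\V_T\iff N(T,S)>0.$$
Theorem \ref{2.7} gives a rule without signs, in which a single forest witnesses the inclusion. It follows that the inclusion problem belongs to NP. These are the main results. Their exact statements need the notation of Section 2.

The results determine which orbital varieties lie in a given closure. They do not concern the separate question of whether these varieties exhaust the closure.

\subsection{}\label{1.5}
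The proof replaces $x\in\gn$ by the matrix function $t-x$. The coordinates of $a(T)$ then become the orders of vanishing of certain minors at $t=0$. When a general point of $\V_S$ is deformed into $\V_T$, the surplus zeros of these minors leave the origin. The matrix must have no poles at the new zeros, and this is an explicit system of equations on their positions. We count the small solutions of this system, and the forests record the rates at which the zeros come together. The main difficulty is to exclude unwanted collisions of zeros. This is done by the residue argument of \ref{3.6}.

\subsection{}\label{1.6}
Several ingredients come from elsewhere. The passage to $t-x$ is Lusztig's \cite{L}. Orders of minors were used to describe Mirkovi\'c--Vilonen cycles in \cite{AK,Ka}, and these cycles were matched with orbital varieties in \cite{D}. Our minors form a cluster of \cite{BFZ}.

Our forests are tropical disks in the sense of \cite{GPS,Ma}, and are close to the flow trees of \cite{AP}. The factors $(-1)^{k-1}/k^2$ in $N(T,S)$ are those of \cite{GPS}. By a theorem of Mandel \cite{Ma}, $N(T,S)$ is a coefficient in a product of the theta functions of \cite{GHKK}. The idea that such coefficients count actual analytic disks is due to Keel and Yu \cite{KY}. It suggested Proposition \ref{3.4}, which we prove directly. The rule without signs uses Mandel's theorem and a positivity theorem of Burcroff, Lee and Mou \cite{BLM}. Theorem \ref{2.4} uses neither.

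\subsection{}\label{1.7}
Section 2 contains the combinatorial definitions, the two theorems and some examples. Theorem \ref{2.4} is proved in Section 3. Theorem \ref{2.7} and its corollary are proved in Section 4. An index of notation follows.

\section{\bf A pair of tableaux and its forests}

\subsection{}\label{2.1}
Put $I=\{(r,j)\mid 0\le r<j\le n\}$. Call $(r,j)$ \emph{inner} if $0<r<j<n$, and \emph{outer} if $0<r<j=n$. Let $\Lambda=\Z^I$, with basis $\{e_i\}$. Define a skew-symmetric form on $\Lambda$ by
$$\la e_i,e_{i'}\ra=\pm1\quad\text{if}\quad \pm(i'-i)\in\{(1,0),\,(0,1),\,(-1,-1)\},$$
all the other values on basis vectors being $0$. Let $\Lin$ be the span of the inner $e_i$. Let $\Lambda^+$ be the set of non-zero elements of $\Lin$ with non-negative coordinates. The degree $|v|$ of a vector is the sum of its coordinates.

\begin{lemma}
No non-zero $v\in\Lin\otimes\Co$ is orthogonal to $\Lambda$.
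\end{lemma}
\begin{proof}
Let $(r,j)$ be lexicographically minimal with $v_{r,j}\ne0$. Then $\la v,e_{r-1,j-1}\ra=v_{r,j}$.
\end{proof}

\subsection{}\label{2.2}
Let $r_T(s)$ be the number of the row of $T$ containing $s$. Define $a(T)\in\Lambda$ by
$$a_{r,j}(T)=\#\{s\le j\mid r_T(s)>r\}.$$
For inner $(r,j)$ one finds
$$\la e_{r,j},a(T)\ra=\delta_{r_T(j+1),\,r+1}-\delta_{r_T(j),\,r}.$$

If $T$ and $S$ have the same shape, then $\V_S\subset\ov\V_T$ only for $S=T$. From now on we assume that the shapes are different. Put $d=a(S)-a(T)$, and note that $d_{0,j}=0$. If some coordinate of $d$ is negative, we attach no forests to the pair and put $N(T,S)=0$.

Otherwise let $m=\sum_r d_{r,n}$, so that $m\ge1$. Introduce \emph{marked leaves} $0,1,\dots,m$ with \emph{charges} $v_0,\dots,v_m\in\Lambda$. Here $v_0=a(T)$, and the list $v_1,\dots,v_m$ contains each outer $e_i$ exactly $d_i$ times.

Let $\bk$ be a choice of a partition of the number $d_i$ for every inner $i$. Each part gives an \emph{unmarked leaf} $p$. Its \emph{colour} $i(p)$ is the index $i$, its size is denoted by $k_p$, and its charge is $v_p=k_pe_{i(p)}$. Let $P$ be the set of unmarked leaves. Let $\Aut\bk$ be the group of permutations of $P$ preserving the charges. The charges of all the leaves add up to $a(S)$.

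\subsection{}\label{2.3}
A \emph{forest} of type $\bk$ consists of $m+1$ rooted trees whose leaves, taken together, are the labelled leaves above. Each tree contains one marked leaf, and may consist of this leaf alone. Each internal vertex has at least two children, which are not ordered.

We identify a vertex $C$ with the set of leaves below it, and call it marked if it contains a marked leaf. Its charge is $v_C=\sum_{q\in C}v_q$. Its parent is denoted by $C^+$.

Take $y\in\Lambda_\R$ and $\gamma\in\R^P$. Given lengths $\ell_C$ for the internal vertices, put
$$y_C=y_{C^+}+\ell_Cv_C,$$
where $y_{C^+}$ means $y$ if $C$ is a root. The forest is \emph{realizable from $(y,\gamma)$} if there are lengths $\ell_C>0$ such that
$$\la v_p,y_{p^+}\ra=\gamma_p\qquad\text{for all }p\in P.$$
Adding these equations from the leaves upwards gives
\begin{equation}\label{sum}
\la v_C,y_{C^+}\ra=\gamma_C:=\sum_{p\in C}\gamma_p\qquad\text{for every unmarked }C.
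\end{equation}
So if $C$ has an unmarked child $C'$ with $\la v_{C'},v_C\ra\ne0$, then
\begin{equation}\label{len}
\ell_C=\frac{\gamma_{C'}-\la v_{C'},y_{C^+}\ra}{\la v_{C'},v_C\ra}.
\end{equation}
Every internal vertex has such a child in the forests which contribute to our theorems. To test realizability one computes \eqref{len} from the roots downwards and checks the signs.

\subsection{}\label{2.4}
A forest is \emph{binary} if each internal vertex $C$ has exactly two children $C',C''$. Its \emph{weight} is then $\prod_C|\la v_{C'},v_{C''}\ra|$.

Choose small real numbers $\gamma_p$, linearly independent over $\Q$. For $y=a(S)$ each length \eqref{len} is a rational constant plus a linear form in $\gamma$. ``Small'' means that the length has the sign of the constant whenever the constant is non-zero. Let $A(\bk)$ be the sum of the weights of the binary forests of type $\bk$ which are realizable from $(a(S),\gamma)$. Put
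$$N(T,S)=\sum_{\bk}\frac{A(\bk)}{|\Aut\bk|}\prod_{p\in P}\frac{(-1)^{k_p-1}}{k_p^2}.$$

\begin{theorem}
The numbers $A(\bk)$ do not depend on $\gamma$, and $N(T,S)$ is a non-negative integer. One has $\V_S\subset\ov\V_T$ if and only if $N(T,S)>0$.
\end{theorem}

\subsection{}\label{2.5}
In the following examples tableaux are written row by row, and $m=1$.

(a) Let $T=13/24$ and $S=14/2/3$. Then $d=e_{1,3}+e_{2,3}+e_{2,4}$. Both unmarked charges are orthogonal to $v_0$, and the three summands of $d$ are orthogonal to $d$. So every binary forest has weight $0$, and $\V_S\not\subset\ov\V_T$. This agrees with \cite[4.1]{M2}.

(b) Let $T=123/456$ and $S=125/36/4$. Then
$$d=e_{1,3}+e_{1,4}+e_{2,4}+e_{2,5}+e_{2,6},$$
and all the unmarked charges are orthogonal to $a(S)$. The forest
$$\big((v_0,e_{2,4}),(e_{1,3},e_{1,4})\big),\qquad (v_1,e_{2,5})$$
has weight $1$. Small positive $\Q$-independent lengths define a $\gamma$ for which it is realizable. There is only one $\bk$, so $\V_S\subset\ov\V_T$.

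(c) Let $T=1234/5$ and $S=125/34$. Then $d=e_{1,3}+2e_{1,4}+e_{1,5}$. Take all $\gamma_p>0$. The leaf of colour $(1,3)$ must lie in the tree of $v_0$, and those of colour $(1,4)$ in the tree of $v_1$. One gets $A=1$ for the partition $(1,1)$ of $d_{1,4}$, and $A=2$ for the partition $(2)$. Thus $N(T,S)=\frac12-\frac24=0$.

\subsection{}\label{2.6}
The rule without signs needs one notion from rank two. Let $X^v$, $v\in\Lambda$, be commuting monomials. For a primitive $e\in\Lambda^+$ and a series $F\in1+X^e\Q[[X^e]]$, let $\theta_F$ be the automorphism $X^v\mapsto X^vF^{\la e,v\ra}$.

Let $L\subset\Lin\otimes\Q$ be a plane on which the form is non-zero. Order the primitive vectors of $L\cap\Lambda^+$ by putting $e<e'$ if $\la e,e'\ra>0$. Given a series $F_e$ for each of them, there are unique series $F'_e$ such that
\begin{equation}\label{order}
\prod_{e\text{ increasing}}\theta_{F_e}=\prod_{e\text{ decreasing}}\theta_{F'_e}.
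\end{equation}
They are found degree by degree \cite{KS,GPS}.

Say that a family $\omega_1,\dots,\omega_s\in\Lambda^+$ \emph{fuses} if it spans such a plane and, for
$$F_e=1+\sum_{\alpha:\ \omega_\alpha\in\Z e}X^{\omega_\alpha},$$
the monomial $X^{\omega_1+\dots+\omega_s}$ occurs in one of the $F'_e$. For instance, let $\la e,e'\ra=1$. Then
$$\theta_{1+X^e}\,\theta_{1+X^{e'}}=\theta_{1+X^{e'}}\,\theta_{1+X^{e+e'}}\,\theta_{1+X^e}.$$
The family $e,e'$ fuses, and the family $e,e,e'$ does not.

\subsection{}\label{2.7}
Let $\mathbf1$ be the type in which all $k_p=1$. Call a forest of type $\mathbf 1$ \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item[(i)] At each unmarked internal vertex the charges of the children fuse.
\item[(ii)] At each marked internal vertex $C$ the charges of the unmarked children are multiples of one primitive vector $e$, and the number of these children is at most $|\la e,v_C\ra|$.
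\end{itemize}
Enumerate $I$ as $i_1,i_2,\dots$ and put $y_S=a(S)+\sum_s\iota^se_{i_s}$, where $\iota>0$ is a sufficiently small transcendental number. For $(y,\gamma)=(y_S,0)$ the lengths \eqref{len} are polynomials in $\iota$, and each has the sign of its lowest term.

\begin{theorem}
One has $\V_S\subset\ov\V_T$ if and only if some admissible forest is realizable from $(y_S,0)$.
\end{theorem}

\begin{cor}
The problem of deciding, from $T$ and $S$, whether $\V_S\subset\ov\V_T$ belongs to NP.
\end{cor}

The proofs go in three steps.
\begin{itemize}
\item[(1)] We reduce the inclusion to the existence of small solutions of a system of equations (\ref{3.1}--\ref{3.5}).
\item[(2)] We count these solutions by binary forests (\ref{3.6}--\ref{3.10}).
\item[(3)] We write $N(T,S)$ as a sum of non-negative terms and find which terms are non-zero (Section 4).
\end{itemize}

\section{\bf Proof of the theorem on inclusions}

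\subsection{}\label{3.1}
Let $H=(\Co^*)^I$. For $v\in\Lambda$ put $\lambda^v=(\lambda^{v_i})_{i\in I}$ and $\chi_v(h)=\prod_ih_i^{\la v,e_i\ra}$. Then $\chi_v(\lambda^{v'})=\lambda^{\la v,v'\ra}$.

For an upper triangular matrix $g$, let $\Delta_{r,j}(g)$ be the minor with rows $1,\dots,j-r$ and columns $r+1,\dots,j$. Put $\Delta_{j,j}=1$ and $\Delta=(\Delta_i)_{i\in I}$. Order the entries of $g$ column by column, from the top down. Then
\begin{equation}\label{tri}
\Delta_{r,j}=g_{j-r,j}\,\Delta_{r,j-1}+(\text{a polynomial in earlier entries}).
\end{equation}
So $\Delta$ is an isomorphism from an open subset of $\bB$ onto $H$. The entries of $g$ are Laurent polynomials in the $\Delta_i$, and no outer minor occurs in a denominator.

For $r>0$ the submatrix defining $\Delta_{r,j}$ has independent variables in all positions on and above its subdiagonal, so its determinant is irreducible. Hence $\prod_{r>0}\Delta_{r,j}$ is a reduced equation on $\bB$.

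Let $R$ be the ring of germs of holomorphic functions of $t$ at $0$. Let $g$ be upper triangular over $R$, with diagonal entries having simple zeros. Column operations give
$$g=(t-x)\,b(t),\qquad x\in\gn,\quad b\in\bB(R).$$
The matrix $x=x(g)$ is unique, since it is the matrix of $t$ on $R^n/gR^n$ in the standard basis. It is a regular function of a finite jet of $g$. The Jordan type of $x_{[j]}$ is given by the elementary divisors of $g_{[j]}$.

\subsection{}\label{3.2}
We first consider the minors at the origin.

\begin{lemma}
{\rm(i)} Let $g$ be meromorphic at $0$, with $\ord\Delta(g)=a(T)$. Then $g$ is holomorphic, its diagonal entries have simple zeros, and $x(g)\in\V_T^\circ$.

{\rm(ii)} There is a dense open set $\Omega_T\subset\V_T^\circ\times\bB$ such that $\ord\Delta((t-x)b(t))=a(T)$ whenever $(x,b(0))\in\Omega_T$.
\end{lemma}
\begin{proof}
(i) The claim on the diagonal follows from $a_{0,j}=j$. Let $l_1\le\dots\le l_j$ be the row lengths of the shape occupied by $1,\dots,j$, padded with zeros. Let $l'_1\le\dots\le l'_{j-1}$ be those for $j-1$. Then $l_k\le l'_k\le l_{k+1}$.

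Let $G_j$ be $g_{[j]}$ with its columns reversed. Its $k$-th leading principal minor is $\pm\Delta_{j-k,j}$, of order $l_1+\dots+l_k$. We show by induction that $G_j$ is a product of a lower unitriangular matrix over $R$, a diagonal matrix with orders $l_1,\dots,l_j$, and an upper unitriangular matrix over $R$. This gives (i).

The case $j=1$ is clear. Such unitriangular factors do not change the leading minors. So by induction we may assume that
$$G_j=\begin{pmatrix}\beta_1&\alpha_1&&\\ \vdots&&\ddots&\\ \beta_{j-1}&&&\alpha_{j-1}\\ \beta_j&0&\cdots&0\end{pmatrix},\qquad\ord\alpha_k=l'_k.$$
The $k$-th leading minor is $\pm\alpha_1\cdots\alpha_{k-1}\beta_k$. Hence $\ord\beta_1=l_1$ and $\ord(\beta_{k+1}/\beta_k)=l_{k+1}-l'_k\ge0$. For $k=j-1,\dots,1$ subtract $\beta_{k+1}/\beta_k$ times row $k$ from row $k+1$. The result is upper bidiagonal. In row $k$ the diagonal entry has order $l_k$, so it divides the next entry $\alpha_k$. This completes the induction.

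(ii) Fix $(r,j)$ and put $k=j-r$. For $x\in\V_T^\circ$ the elementary divisors give
$$\textstyle\bigwedge^k(t-x_{[j]})=t^{a_{r,j}(T)}\big(\Phi(x)+O(t)\big),\qquad\Phi(x)\ne0.$$
The coefficient of $t^{a_{r,j}(T)}$ in our minor is a matrix coefficient of $\Phi(x)b(0)$. It is taken on lowest weight vectors of $\bigwedge^k\Co^j$ and of its dual, and the $\bB$-orbits of these vectors span the two spaces. Replacing $(x,b)$ by $(b'xb'^{-1},b'b)$ replaces $\Phi(x)b$ by $b'\Phi(x)b$. So the coefficient is not identically zero on the irreducible variety $\V_T^\circ\times\bB$. Let $\Omega_T$ be the set where none of these coefficients vanishes.
\end{proof}

\subsection{}\label{3.3}
Next we consider a simple zero of one minor.

\begin{lemma}
Let $i=(r,j)$ be inner and let $g$ be meromorphic near $z$. Suppose that $\Delta_i(g)$ has a simple zero at $z$, and that the other $\Delta_{i'}(g)$ are holomorphic and non-zero there. Then $g$ is holomorphic at $z$ if and only if $\chi_{e_i}(\Delta(g))(z)=-1$.
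\end{lemma}
\begin{proof}
Write $[J]$ for the minor with columns $J$ and the first $|J|$ rows. For $\alpha<\beta<\gamma$ outside $J$ there is the Pl\"ucker relation
$$[J\beta][J\alpha\gamma]=[J\alpha][J\beta\gamma]+[J\gamma][J\alpha\beta].$$
Apply it to $J=\{r+1,\dots,j-1\}$ with $(r,j,j+1)$, and to $J=\{r+2,\dots,j-1\}$ with $(r+1,j,j+1)$. With $Q=[r+1,\dots,j-1,j+1]$ we get, modulo $\Delta_{r,j}$,
$$\Delta_{r-1,j-1}\Delta_{r,j+1}+Q\Delta_{r-1,j}\equiv0,\qquad\Delta_{r+1,j}Q\equiv\Delta_{r,j-1}\Delta_{r+1,j+1}.$$
For $r=j-1$ the second congruence holds trivially. Therefore
\begin{equation}\label{exch}
\Delta_{r+1,j}\Delta_{r-1,j-1}\Delta_{r,j+1}+\Delta_{r-1,j}\Delta_{r,j-1}\Delta_{r+1,j+1}\equiv0.
\end{equation}
The ratio of these two monomials is $\chi_{e_i}(\Delta)$.

When $g$ is recovered from \eqref{tri}, we divide by $\Delta_{r,j}$ only once, in the equation $\Delta_{r,j+1}=g_{j+1-r,j+1}\Delta_{r,j}+Q'$. The earlier entries, and hence $Q'$, are holomorphic. So $g$ is holomorphic if and only if $\Delta_{r,j+1}(z)=Q'(z)$. Setting $g_{j+1-r,j+1}=0$ in \eqref{exch} replaces $\Delta_{r,j+1}$ by $Q'$ and leaves a congruence in the earlier entries. Evaluating it at $z$ proves the lemma.
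\end{proof}

\subsection{}\label{3.4}
Let $\U$ be the variety of $I$-tuples $u(t)$ of polynomials of degree at most $D$ with $u(0)\in H$. Here $D$ is fixed and large. Call a point \emph{generic} if its coordinates are algebraically independent over $\Q$. Generic points are dense in the classical topology.

Assume that $d\ge0$ and fix $\bk$. A \emph{configuration} assigns a number $z_q$ to every leaf, with $z_0=0$. Write $w=(z_1,\dots,z_m)$ and $z=(z_p)_{p\in P}$. We use the maximum norm on these vectors. A configuration is \emph{simple} if all the $z_q$ are distinct. It is \emph{regular} if only unmarked leaves of the same colour may share a position. Put
$$f(t)=u(t)\prod_q(t-z_q)^{v_q},\qquad
Y_p=\chi_{e_{i(p)}}(u(z_p))\prod_{q\ne p}(z_p-z_q)^{\la e_{i(p)},v_q\ra}.$$
For a regular configuration, $Y_p$ is the value of $\chi_{e_{i(p)}}\circ f$ at $z_p$. We study the system
\begin{equation}\label{sys}
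Y_p(u,w,z)=-1\qquad(p\in P)
\end{equation}
in the unknown $z$.

\begin{prop}
Let $u^0\in\U$ be generic. For every sufficiently small $\rho>0$ there is a neighbourhood $\mathcal N$ of $(u^0,0)$ with the following property. For $(u,w)\in\mathcal N$ the system \eqref{sys} has finitely many regular solutions with $|z|<\rho$. If $(u,w)$ is generic, their number is $A(\bk)/\prod_pk_p$.
\end{prop}

\subsection{}\label{3.5}
Let us deduce Theorem \ref{2.4} from this proposition.

\begin{proof}[Proof of Theorem \ref{2.4}]
The independence of $\gamma$ is immediate. Consider the system of type $\mathbf1$, and a partition of its unmarked leaves into blocks of one colour each. The regular solutions which are constant on the blocks are the regular solutions of the type $\bk$ given by the block sizes. Put $d!=\prod_{i\text{ inner}}d_i!$. There are $d!/(|\Aut\bk|\prod k_p!)$ set partitions of type $\bk$, and their M\"obius function is $\prod(-1)^{k_p-1}(k_p-1)!$. M\"obius inversion now gives the following.

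\smallskip
$(*)$ For generic $(u,w)$ near $(u^0,0)$, the system of type $\mathbf1$ has exactly $d!\,N(T,S)$ simple solutions with $|z|<\rho$.
\smallskip

The group $\Aut\mathbf1$, of order $d!$, permutes these solutions freely. So $N(T,S)$ is a non-negative integer.

For $u\in\U$ put $g_u=\Delta^{-1}(u(t)t^{a(S)})$. By Lemma \ref{3.2}(i), $u\mapsto x(g_u)$ is a morphism $\U\to\V^\circ_S$. For an arbitrary holomorphic $u$ with $u(0)\in H$, the matrix $x(g_u)$ depends only on a bounded jet of $u$. So for large $D$ the morphism is dominant, by Lemma \ref{3.2}(ii).

Suppose that $N(T,S)>0$, and let $u^0$ be generic. By $(*)$ there is a sequence of simple solutions with $u=u^0$ and $(w,z)\to0$. Fix a closed disc about $0$ on which $u^0(t)\in H$. The matrices $g=\Delta^{-1}(f)$ are holomorphic on this disc. Indeed, this holds at $0$ by \ref{3.2}, at $z_1,\dots,z_m$ by \ref{3.1}, and at the $z_p$ by \ref{3.3}. They converge to $g_{u^0}$ uniformly on the boundary circle, and hence on the disc. Since $x(g)\in\V_T^\circ$, we get $x(g_{u^0})\in\ov\V_T$. Such points are dense in $\V_S$, so $\V_S\subset\ov\V_T$.

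Conversely, suppose that $\V_S\subset\ov\V_T$. Take $u^0$ generic and $\rho$ small, with $u^0(t)\in H$ for $|t|\le2\rho$. On this disc write $g_{u^0}=(t-x^0)b(t)$. We can choose $(x,b')\in\V_T^\circ\times\bB$, arbitrarily close to $(x^0,1)$, with two properties:
\begin{itemize}
\item[(a)] $(x,b(0)b')\in\Omega_T$;
\item[(b)] for $g=(t-x)b(t)b'$, the function $\prod_{r>0}\Delta_{r,j}(g)$ has only simple zeros in $0<|t|<2\rho$.
\end{itemize}
To do so, first take $x$ in the projection of $\Omega_T$, which is dense in $\ov\V_T$. Then (a) holds for almost all $b'$. So does (b), since by Sard's theorem almost every translate of a curve in $\bB$ meets a given reduced hypersurface transversally at smooth points.

Now $\ord\Delta(g)=a(T)$. By Rouch\'e's theorem $d\ge0$, and
$$\Delta(g)=\tilde u(t)\prod_q(t-z_q)^{v_q}$$
for a simple configuration of type $\mathbf1$. As $(x,b')\to(x^0,1)$, all the $z_q$ tend to $0$, and $\tilde u\to u^0$ uniformly on $|t|\le\rho$. By Lemma \ref{3.3} the equations \eqref{sys} hold for $\tilde u$.

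These equations involve only the values $\tilde u(z_p)$. So we may replace $\tilde u$ by the sum $u$ of $u^0$ and the Lagrange polynomial of $\tilde u-u^0$ at the points $z_p$. Hermite's integral formula on $|t|=\rho$ shows that $u\to u^0$. We thus get a simple solution with $|z|<\rho$ over some $(u,w)$ arbitrarily close to $(u^0,0)$. It is isolated, by the proposition. An isolated solution of $|P|$ holomorphic equations in $|P|$ unknowns persists under small perturbations. So we may take $(u,w)$ generic, and then $N(T,S)>0$ by $(*)$.
\end{proof}

\subsection{}\label{3.6}
The rest of this section proves Proposition \ref{3.4}. The following lemma will control the collisions.

\begin{lemma}
Let $\omega_0\in\Lambda$ and $\omega_1,\dots,\omega_l\in\Lambda^+$, with $l\ge1$. Put $\omega=\omega_0+\dots+\omega_l$, and assume that $\la\omega_\alpha,\omega\ra=0$ for $\alpha\ge1$. Let $E$ be the closure of the set of $h\in H$ for which there are distinct numbers $\zeta_0=0,\zeta_1,\dots,\zeta_l$ with
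\begin{equation}\label{bub}
\chi_{\omega_\alpha}(h)\prod_{\beta\ne\alpha}(\zeta_\alpha-\zeta_\beta)^{\la\omega_\alpha,\omega_\beta\ra}=\pm1\qquad(1\le\alpha\le l).
\end{equation}
Then $E$ has codimension at least $1$. If $\omega_0=0$ and $\omega_1,\dots,\omega_l$ are not all proportional, it has codimension at least $2$.
\end{lemma}
\begin{proof}
We may assume that $E$ is not empty. At a solution $(h,\zeta)$, let $W$ be the space of $(\xi,\eta)\in\Lambda_\Co\times\Co^l$ satisfying the linearized equations
$$\la\omega_\alpha,\xi\ra+\sum_{\beta\ne\alpha}\la\omega_\alpha,\omega_\beta\ra\frac{\eta_\alpha-\eta_\beta}{\zeta_\alpha-\zeta_\beta}=0\qquad(1\le\alpha\le l),$$
where $\eta_0=0$. By generic smoothness we can choose $(h,\zeta)$ so that the components $\xi$ fill a space of dimension at least $\dim E$. To $(\xi,\eta)\in W$ attach
$$\sigma(t)=\xi-\sum_{\beta\ge1}\frac{\eta_\beta\,\omega_\beta}{t-\zeta_\beta}.$$
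For general $t$ the values $\sigma(t)$ form a space $W_t$ of dimension at least $\dim E$.

Let $\sigma_\alpha$ be the constant term of $\sigma$ at $\zeta_\alpha$. The linearized equations say that
$$\la\omega_\alpha,\sigma_\alpha\ra=-\kappa_\alpha\eta_\alpha,\qquad
\kappa_\alpha=\sum_{\beta\ne\alpha}\frac{\la\omega_\alpha,\omega_\beta\ra}{\zeta_\alpha-\zeta_\beta}.$$
Take two elements of $W$. The function $\la\sigma(t),\sigma'(t)\ra$ has no double poles, and its residue at $\zeta_\alpha$ is
$$-\eta_\alpha\la\omega_\alpha,\sigma'_\alpha\ra+\eta'_\alpha\la\omega_\alpha,\sigma_\alpha\ra=0.$$
So it is the constant $\la\xi,\xi'\ra$. In particular, if $\xi=0$ then $\sigma(t)$ lies in $\Lin\otimes\Co$ and is orthogonal to $W_t$. By Lemma \ref{2.1}, independent vectors of this kind impose independent conditions on $W_t$.

Since $\la\omega_\alpha,\omega\ra=0$, we have $(0,\zeta)\in W$. It gives the vector $\sum\zeta_\beta\omega_\beta/(t-\zeta_\beta)$, which is non-zero for general $t$. This proves the first claim.

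If $\omega_0=0$, then also $(0,(1,\dots,1))\in W$, which gives $\sum\omega_\beta/(t-\zeta_\beta)$. The span of the two vectors contains $\omega$. It is a plane for general $t$ unless every $\omega_\beta$ is proportional to $\omega$. This proves the second claim.
\end{proof}

\subsection{}\label{3.7}
We now let the right hand sides of \eqref{sys} vary. Put $\mathcal B=\U\times\Co^m\times(\Co^*)^P$. Let $\Gamma\subset\mathcal B\times\Co^P$ consist of the points $(u,w,c,z)$ such that the configuration is simple, $u(z_p)\in H$, and $c_p=Y_p(u,w,z)$ for all $p$. Let $Z$ be its closure. Since $\Gamma$ is a graph, $Z$ is irreducible and $\dim Z=\dim\mathcal B$. It is defined over $\Q$.

Every point of $Z$ is the limit at $s=0$ of a holomorphic arc which lies in $\Gamma$ for $s\ne0$. The \emph{clusters} of the arc are the sets of leaves of the form $\{q\mid\ord_s(z_q-z_{q'})\ge\tau\}$. They form a rooted tree, and we use the terminology of \ref{2.3} for it.

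Assume that at the limit all $c_p=-1$ and all $u(z_q)\in H$. A \emph{class} is the set $C$ of all leaves with a given limit position $z_C$. It is a cluster. Using the limit values, put
$$h_C=u(z_C)\prod_{q\notin C}(z_C-z_q)^{v_q}\in H.$$

\begin{lemma}
There is a finite list of closed subvarieties of $H$, defined over $\Q$ and independent of the arc, with the following properties.
\begin{itemize}
\item[(i)] If $C$ is unmarked, then $h_C$ lies in one of codimension $\ge1$.
\item[(ii)] The same holds if $C$ is marked, $|C|>1$, and all the marked leaves of $C$ lie in one child.
\item[(iii)] If $C$ is unmarked and contains two colours, then $h_C$ lies in one of codimension $\ge2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $C'$ be an unmarked cluster. Multiply the equations $Y_p^{k_p}=c_p^{k_p}$ over $p\in C'$. By skew-symmetry the differences inside $C'$ cancel up to sign. For $q\notin C'$, the leading term of $z_p-z_q$ does not depend on $p\in C'$. Hence, for any $p\in C'$,
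\begin{equation}\label{prod}
\chi_{v_{C'}}\Big(u(z_p)\prod_{q\notin C'}(z_p-z_q)^{v_q}\Big)\longrightarrow\pm1\qquad(s\to0).
\end{equation}

(i) Take $C'=C$. Then $\chi_{v_C}(h_C)=\pm1$, and this character is non-trivial by \ref{2.1}.

(ii) Let $C_0,\dots,C_l$ be the children of $C$, with $C_0$ marked, and let $\omega_\alpha$ be their charges. Relative to a point of $C_0$, the points of $C_\alpha$ have positions $s^\tau(\zeta_\alpha+o(1))$. Here $\tau>0$ and the $\zeta_\alpha$ are distinct. For $C'=C_\alpha$, $\alpha\ge1$, the expression in \eqref{prod} is asymptotic to $s^{\tau\la\omega_\alpha,v_C\ra}$ times the left side of \eqref{bub} with $h=h_C$. So $\la\omega_\alpha,v_C\ra=0$, and \eqref{bub} holds. Apply Lemma \ref{3.6}.

(iii) Let $e$ be the primitive vector in the direction of $v_C$. It is not a basis vector. Starting at $C$, pass to a child as long as all the children have charges proportional to $e$. We cannot reach a leaf in this way. So we stop at a cluster whose charge is proportional to $e$, while the charges $\omega_1,\dots,\omega_l$ of its children are not all proportional.

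Apply \eqref{prod} to these children. The clusters left aside on the way down have charges which are positive multiples of $e$. So the expression is asymptotic to $\lambda(s)^{\la\omega_\alpha,e\ra}$ times the left side of \eqref{bub}, with $h=h_C$, $\omega_0=0$ and $\lambda(s)\to0$. Again $\la\omega_\alpha,e\ra=0$, and \eqref{bub} holds. Translate the $\zeta_\alpha$ so that none is zero, and apply the second claim of Lemma \ref{3.6}.

Only finitely many families of charges can occur, so the list is finite.
\end{proof}

\subsection{}\label{3.8}
Let $o=(u^0,0,-1,0)$, with $u^0$ generic. We claim that there is a constant $K_0$ such that
\begin{equation}\label{bound}
|z|\le K_0|w|\qquad\text{on $Z$ near $o$.}
\end{equation}
It suffices to prove this on $\Gamma$. If it fails, then for some $p$ the point $(o,0)$ lies in the closure of the graph of the rational map $w/z_p$ on $\Gamma$. So there is an arc tending to $o$ along which $w/z_p\to0$. All the leaves form one class $C$, with $h_C=u^0(0)$, and the marked leaves lie in one child. This contradicts Lemma \ref{3.7}(ii).

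Take $\rho$ small, and then a small ball $\mathcal N'\subset\mathcal B$ about $(u^0,0,-1)$. We may assume that on $\mathcal N'$ one has $|w|<\rho$, $K_0|w|<\rho/2$, and $u(t)\in H$ for $|t|\le\rho$. By \eqref{bound} the projection
$$\pi:\ Z\cap(\mathcal N'\times\{|z|<\rho\})\longrightarrow\mathcal N'$$
is proper. Its fibres are compact analytic subsets of $\Co^P$, so they are finite. The source is empty or has pure dimension $\dim\mathcal N'$. Thus $\pi$ is a branched covering, of some degree $\deg\pi\ge0$.

Near a regular configuration, $Z$ is the graph of the holomorphic map $(Y_p)$. So the regular solutions of \eqref{sys} with $|z|<\rho$ lie in the fibre $\pi^{-1}(u,w,-1)$. This proves the finiteness in Proposition \ref{3.4}, with $\mathcal N=\{(u,w)\mid(u,w,-1)\in\mathcal N'\}$.

\subsection{}\label{3.9}
\begin{lemma}
Let $(u,w)\in\mathcal N$ be generic. Every point of $\pi^{-1}(u,w,-1)$ is a regular configuration, and $\pi$ is a local isomorphism there. Hence \eqref{sys} has exactly $\deg\pi$ regular solutions with $|z|<\rho$.
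\end{lemma}
\begin{proof}
Consider the classes of a point of the fibre. Each contains at most one marked leaf. Let $l$ be the number of unmarked classes. Keeping this partition of the leaves, let $\mathcal X$ be the variety of all $u$, $w$ and positions of the unmarked classes, such that the $z_C$ are distinct and $u(z_C)\in H$. Since $(u,w)$ is generic, a subvariety of $\mathcal X$ which is defined over $\Q$ and contains our point has codimension at most $l$.

For each class, record the value $h_C$ and the logarithmic derivative at $z_C$ of $f(t)(t-z_C)^{-v_C}$. Since $D$ is large, Hermite interpolation shows that the resulting map $\mathcal X\to\prod_C(H\times\Lambda_\Co)$ is a submersion. So the codimensions of conditions on these data add up.

By Lemma \ref{3.7}(i), each unmarked class already imposes one condition, and there is no room for another. By \ref{3.7}(ii) and (iii), each marked class is a single leaf and each unmarked class $C$ has a single colour $i(C)$. So the configuration is regular. For the same reason, the logarithmic derivative $\kappa_C$ of $\chi_{e_{i(C)}}\circ f$ at $z_C$ is non-zero.

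The $l$ equations $\chi_{e_{i(C)}}(h_C)=-1$ have independent differentials on $\mathcal X$. By generic smoothness, their Jacobian $J$ with respect to the $l$ unmarked positions is invertible at our point. Now let $\eta$ be in the kernel of $\partial Y/\partial z$, and put $\eta_q=0$ for marked $q$. For $p\in C$ we have
$$\kappa_C\,\eta_p=\sum_{q\notin C}\frac{\la e_{i(C)},v_q\ra\,\eta_q}{z_C-z_q}.$$
So $\eta$ is constant on each class. It then lies in the kernel of $J$, and $\eta=0$.
\end{proof}

\subsection{}\label{3.10}
The next lemma completes the proof of Proposition \ref{3.4}.

\begin{lemma}
One has $\deg\pi=A(\bk)/\prod_pk_p$.
\end{lemma}
\begin{proof}
Choose a generic $(u,\bar w,c)$ with $(u,0,c)\in\mathcal N'$, and put $w=\epsilon\bar w$. Over a generic point of $\mathcal B$, the fibre of $Z$ is finite and lies in $\Gamma$, and the projection is unramified there. Let $K$ be the field of Puiseux series in $\epsilon$. By \eqref{bound}, $\deg\pi$ is the number of simple solutions of
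\begin{equation}\label{gen}
Y_p(u,\epsilon\bar w,z)=c_p\qquad(p\in P)
\end{equation}
in $K$ with all $\ord_\epsilon z_p\ge1$.

Choose a valuation $\nu_0:\Co^*\to\R$ which is trivial on $\Q(u,\bar w)$ and has $k_p\nu_0(c_p)=\gamma_p$. Define a valuation on $K$, with values in the lexicographically ordered group $\R^2$, by
$$\nu(\alpha\epsilon^q+\text{higher terms})=(q,\nu_0(\alpha)).$$

\emph{The forest of a solution.} A solution has a tree of clusters with respect to $\nu$. For an internal vertex $C$, let $\tau_C$ be the least valuation of a difference inside $C$. For any $q'\in C$ put
$$y_C=\sum_q\min\big(\tau_C,\nu(z_{q'}-z_q)\big)v_q.$$
Then $y_C=y_{C^+}+(\tau_C-\tau_{C^+})v_C$, and at the root $O$ we have $y_O=\tau_O\,a(S)$. Taking valuations in \eqref{gen} gives $\la v_p,y_{p^+}\ra=(0,\gamma_p)$.

If $O$ had an unmarked child $C$, then as in \eqref{sum} we would have $\tau_O\la v_C,a(S)\ra=(0,\gamma_C)$. This is impossible, since the first component of $\tau_O$ is positive and $\gamma_C\ne0$. So all the children of $O$ are marked. The difference of any two marked positions has valuation $(1,0)$. Hence $\tau_O=(1,0)$, and each child contains exactly one marked leaf. Removing $O$ leaves a forest of type $\bk$.

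This forest has at most $|P|$ internal vertices, with equality only if it is binary. The $|P|$ independent numbers $\gamma_p$ are integer combinations of the second components of the $\tau_C$. So the forest is binary, and the linear system for the $\tau_C$ is non-singular.

To compute its determinant, pass to the unknowns $\ell_C=\tau_C-\tau_{C^+}$. Choose an unmarked child $C'$ of each internal vertex $C$, and replace the equations by their sums over the sets $C'$. Both changes are unimodular, since the indicator of every unmarked vertex is an integer combination of those of the chosen ones. The new system is triangular, with diagonal entries $\la v_{C'},v_{C''}\ra$. Thus the absolute value of the determinant is the weight of the forest, and the $\ell_C$ are given by \eqref{len}. Since $\gamma$ is small, they are all positive in $\R^2$ exactly when the forest is realizable from $(a(S),\gamma)$.

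\emph{The solutions with a given forest.} Fix a realizable binary forest of non-zero weight, and the resulting $\tau_C$. Give each vertex a representative leaf, inherited from one of its children, and choose the marked leaf whenever there is one. Let $\eta_C$ be the difference of the positions of the representatives of the two children of $C$. The $\eta_C$ are affine coordinates on $K^P$. A solution has the given forest if and only if $\nu(\eta_C)=\tau_C$ for all $C$.

If $C$ is the smallest vertex containing two leaves $p$ and $q$, then $z_p-z_q$ is $\pm\eta_C$ plus an integer combination of coordinates of larger valuation. If $p$ and $q$ lie in different trees, the dominant term is the difference of the two marked positions. Keep only the dominant terms in \eqref{gen}, and replace $u(z_p)$ by $u(0)$. We get a system
$$\prod_C\eta_C^{M_{pC}}=b_p,\qquad b_p\in K^*.$$
The linear system above has matrix $(k_pM_{pC})$. So $|\det M|$ is the weight divided by $\prod k_p$.

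This monomial system has a solution $\eta^0$ in $K$, and $\nu(\eta^0_C)=\tau_C$. Substitute $\eta_C=\eta_C^0\eta'_C$ in \eqref{gen} and divide the $p$-th equation by $c_p$. We get equations over the valuation ring in the units $\eta'_C$, whose reduction is $\prod_C(\eta'_C)^{M_{pC}}=1$. The residue field is algebraically closed of characteristic $0$, so the reduction has $|\det M|$ solutions, all non-degenerate. A valuation ring of an algebraically closed field is henselian, so each of them lifts uniquely. Summing over the forests proves the lemma.
\end{proof}

\section{\bf On the rule without signs}

\subsection{}\label{4.1}
Assume that $d\ge0$. We discard the terms of degree greater than $|d|$ in all the series $F$.

A \emph{wall} consists of a primitive $e\in\Lambda^+$, a series $F\in1+X^e\Q[[X^e]]$, and a cone of codimension one in $\Lambda_\R$. The cone is cut out in $e^\perp$ by finitely many inequalities $\la v,\cdot\ra\ge0$ with $v\in\Lin$. A path crossing the wall acquires the factor $\theta_F$ if $\la e,\cdot\ra$ decreases, and $\theta_F^{-1}$ if it increases. Later factors are written on the left.

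There is a finite collection $\mathfrak D$ of walls, the scattering diagram, with the following properties (\cite[Theorem 1.21]{GHKK}, \cite[\S2.1]{Ma}).
\begin{itemize}
\item[(a)] For each inner $i$ it contains the hyperplane $e_i^\perp$ with the series $1+X^{e_i}$.
\item[(b)] No other wall contains its own vector $e$.
\item[(c)] The product along a general closed path is the identity.
\end{itemize}

A \emph{broken line}, read from its endpoint, starts at $y_S$ with an exponent $v$ and moves in the direction $v$. Suppose that it crosses walls with vector $e$, the product of whose series is $F$. It may then choose a non-constant term $cX^{v'}$ of $F^{|\la e,v\ra|}$ and continue with the exponent $v-v'$. Its contribution is the product of the chosen coefficients $c$, times the monomial of its exponent at $y_S$. The theta function $\vartheta_v$ is the sum of the contributions of the broken lines which go to infinity with exponent $v$.

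Mandel's theorem \cite[Theorem 3.9]{Ma}, for the Poisson torus algebra, computes the coefficient of $X^{a(S)}$ in $\vartheta_{v_0}\cdots\vartheta_{v_m}$. It is the sum over $\bk$ of $|\Aut\bk|^{-1}\prod_p(-1)^{k_p-1}k_p^{-2}$ times a weighted number of tropical disks. In our terms these disks are the binary forests realizable from $(y_S,\gamma')$, for generic and sufficiently small $\gamma'$, with the weights of \ref{2.4}.

By translation, these are the forests realizable from $(a(S),\gamma)$ with $\gamma_p=\gamma'_p-\la v_p,y_S-a(S)\ra$. Therefore
\begin{equation}\label{theta}
N(T,S)=\text{the coefficient of $X^{a(S)}$ in }\vartheta_{v_0}\cdots\vartheta_{v_m}.
\end{equation}

\subsection{}\label{4.2}
In \eqref{order} let $c_v$ and $c'_v$ be the coefficients of $X^v$ in the series $F_e$ and $F'_e$. For a rank two lattice whose form is the determinant, \cite[Theorem 1.2]{BLM} states that each $c'_v$ is a polynomial in the $c_\omega$ with non-negative integer coefficients.

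The same then holds for our plane $L$. To treat $F'_e$, complete $e$ to a basis $e,e'$ of $L\cap\Lambda$, and pass to the larger lattice with basis $e,\ e'/\la e,e'\ra$. On it the form is the determinant, and $e$ is still primitive. Each of the other series is replaced by a positive integral power of itself, which preserves positivity.

By homogeneity, a monomial $c_{\omega_1}\cdots c_{\omega_s}$ of $c'_v$ has $\sum\omega_\alpha=v$. If only one $F_e$ differs from $1$, then $F'_e=F_e$. So $c'_v$ is $c_v$ plus monomials whose indices span $L$. Comparing with the definition in \ref{2.6}, we get the following.

\begin{lemma}
Assume that $c_\omega\ge0$ for $|\omega|<|v|$. Then $c'_v\ge c_v$. The inequality is strict if and only if $v$ is the sum of a family $\omega_1,\dots,\omega_s\in L$ which fuses and has all $c_{\omega_\alpha}>0$.
\end{lemma}

\subsection{}\label{4.3}
For a subset of $\Lambda_\R$, let $\Ann$ denote the space of vectors of $\Lin\otimes\Q$ orthogonal to it. Let $e\in\Lambda^+$ be primitive. Call the ray $y+\R_{>0}e$ \emph{general} if its $\Ann$ is $\Q e$. In this case let $F_{y,e}$ be the product of the series of the walls containing $y+\tau e$, for small $\tau>0$.

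By a \emph{tree from $y$} we mean a single unmarked tree, whose leaf charges are inner basis vectors, which satisfies \ref{2.7}(i) and is realizable from $(y,0)$.

\begin{lemma}
For a general ray, $F_{y,e}$ has non-negative coefficients. For a positive multiple $v$ of $e$ with $|v|\le|d|$, the monomial $X^v$ occurs in $F_{y,e}$ if and only if there is a tree from $y$ of charge $v$.
\end{lemma}
\begin{proof}
We use induction on $|v|$, for all general rays at once. Call a point of the ray \emph{special} if it lies on the boundary of a wall, or if it is orthogonal to some $\omega\in\Lambda^+\setminus\Z e$ with $|\omega|\le|d|$. There are finitely many special points. The root of a tree with more than one leaf is placed at a special point, by \eqref{sum}.

Far along the ray only the walls containing $e$ remain. By (a) and (b), the series there is $1+X^e$ if $e$ is a basis vector, and $1$ otherwise. The only trees from such a point are single leaves, so the lemma holds there. We now move back towards $y$. Neither the series nor the set of trees changes between special points.

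Let $y'$ be special. Then $L=\Ann(y')$ is strictly larger than $\Q e$. A vector of $L$ orthogonal to $e$ is orthogonal to the whole ray. Hence $L$ is a plane on which the form is non-zero. It follows that $y'+\R_{>0}e'$ is general for every primitive $e'\in L\cap\Lambda^+$.

Near $y'$ the walls are invariant under translation by $L^\perp$. They meet the transversal plane $y'+L_\R$ in the half-lines $y'\pm\R_{\ge0}e'$. Property (c) for a small loop in this plane is the relation \eqref{order}. Here $F_{e'}=F_{y',e'}$, and $F'_e$ is the series on our ray just before $y'$.

Apply Lemma \ref{4.2} and the induction hypothesis. On passing $y'$ the coefficient of $X^v$ does not decrease. It increases exactly when there are trees from $y'$ whose charges fuse and add up to $v$. This says that there is a tree of charge $v$ with its root at $y'$, and these are the only new trees.
\end{proof}

\subsection{}\label{4.4}
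\begin{proof}[Proof of Theorem \ref{2.7}]
Since $\iota$ is transcendental, Lemma \ref{2.1} gives $\Ann(y_S)=0$. Suppose that a segment with direction $v$ has zero $\Ann$. Then the $\Ann$ of each of its points is either zero or a line $\Q e$ with $\la e,v\ra\ne0$. A bend does not change $\la e,v\ra$, so the next segment again has zero $\Ann$. Consequently, at every possible bending point $y$ of a broken line, the ray $y+\R_{>0}e$ is general and the series to be used is $F_{y,e}$.

By Lemma \ref{4.3} all the contributions to \eqref{theta} are positive. Moreover, a monomial $X^{v'}$ occurs in $F_{y,e}^{|\la e,v\ra|}$ exactly when $v'$ is the total charge of at most $|\la e,v\ra|$ trees from $y$.

So $N(T,S)>0$ if and only if there are $m+1$ broken lines, going to infinity with exponents $v_0,\dots,v_m$, whose exponents at $y_S$ add up to $a(S)$. Attach the corresponding trees at their bends. The result has $d_i$ leaves of each inner colour $i$, and it is an admissible forest realizable from $(y_S,0)$. Conversely, in such a forest the paths from the roots to the marked leaves are broken lines of this kind. Now apply Theorem \ref{2.4}.
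\end{proof}

\subsection{}\label{4.5}
\begin{proof}[Proof of Corollary \ref{2.7}]
The certificate is the forest of Theorem \ref{2.7}. It has $|d|+1\le n^3$ leaves. The lengths \eqref{len} are polynomials in $\iota$ of degree at most $|I|$. They are found by fewer than $n^3$ successive linear substitutions, whose numerators and denominators are polynomially bounded. So their coefficients have polynomial bit length, and their signs can be checked in polynomial time. Condition \ref{2.7}(ii) is immediate.

For \ref{2.7}(i) we solve \eqref{order} up to degree $|d|$. This takes polynomially many operations on truncated series in two variables. It remains to bound the integers $c'_v$. Apply both sides of \eqref{order} to $X^\omega$, where $\omega$ is a member of the family with $\la v,\omega\ra\ne0$, and compare the coefficients of $X^{\omega+v}$. This expresses a non-zero integral multiple of $c'_v-c_v$ as a signed sum of products. Each product has at least two factors, which are coefficients whose degrees add up to $|v|$. The number of products, counted with multiplicity, is at most $2^{n^{O(1)}}$. By induction $|c'_v|\le\big(2^{n^{O(1)}}\big)^{2|v|-1}$. So these integers, and those in the partial products, have polynomial bit length.
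\end{proof}

\bigskip
\centerline{INDEX OF NOTATION}
\medskip
\noindent
\begin{tabular}{llll}
\ref{1.1}&$\gn,\ \bB$&\ref{2.7}&$\mathbf1,\ y_S$, admissible\\
\ref{1.2}&$x_{[j]},\ \V_T^\circ,\ \V_T$&\ref{3.1}&$H,\ \chi_v,\ \Delta,\ x(g)$\\
\ref{2.1}&$I,\ \Lambda,\ \Lin,\ \Lambda^+,\ \la\,,\ra$&\ref{3.2}&$\Omega_T$\\
\ref{2.2}&$a(T),\ d,\ m,\ \bk,\ P,\ v_q$&\ref{3.4}&$\U,\ f,\ Y_p$, simple, regular\\
\ref{2.3}&$C^+,\ v_C,\ y_C,\ \ell_C$, realizable&\ref{3.7}&$\mathcal B,\ \Gamma,\ Z,\ h_C$\\
\ref{2.4}&$A(\bk),\ N(T,S)$, weight&\ref{4.1}&$\mathfrak D,\ \vartheta_v$\\
\ref{2.6}&$\theta_F,\ F'_e$, fuses&\ref{4.3}&$\Ann,\ F_{y,e}$
\end{tabular}

\end{document}
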